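# Many Models Without the Weak Diamond and Applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** The following are theorems of ZFC.

1. If the class of atomic models of a countable complete theory is not $\omega$-stable, then it has $2^{\aleph_1}$ nonisomorphic models of size $\aleph_1$. The same therefore holds for complete sentences of $L_{\omega_1,\omega}$. Keisler and Shelah obtained this from $2^{\aleph_0}<2^{\aleph_1}$.
2. A sentence of $L_{\omega_1,\omega}$ with at least one but fewer than $2^{\aleph_1}$ models of size $\aleph_1$ has a model of size $\aleph_2$.
3. Let $\mathbf K$ be an abstract elementary class (AEC) with finite character and $\operatorname{LS}(\mathbf K)=\aleph_0$. If $I(\aleph_0,\mathbf K)=1$ and $I(\aleph_1,\mathbf K)<2^{\aleph_1}$, then $\mathbf K$ has amalgamation and is stable in $\aleph_0$.

**Table of contents**

1. Introduction
2. Preliminaries
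3. Coding stationary sets
4. Large types and independence
5. Uniqueness of amalgams
6. Finitely many colors
7. Limit types and the main theorem
8. Applications

## 1. Introduction

The sharpest axiomatizations in Leung's paper [Leu21] need amalgamation at the Löwenheim–Skolem number $\lambda$. To obtain it from categoricity, Leung invokes a theorem of Shelah [Leu21, Fact 3.13]: when $2^\lambda<2^{\lambda^+}$, an AEC that is categorical in $\lambda$ and has an intermediate number of models in $\lambda^+$ has amalgamation in $\lambda$. The cardinal arithmetic cannot be removed in general. Under Martin's Axiom and $\neg$CH, Shelah [Sh87, §6] has an AEC that is categorical in $\aleph_0$ and $\aleph_1$ but has neither amalgamation nor stability in $\aleph_0$.

That example uses the quantifier "there exist uncountably many". The theorem originated in $L_{\omega_1,\omega}$ [Sh75, Sh83], where it also yields $\omega$-stability and is the first step of Shelah's classification theory. Baldwin, Laskowski and Shelah have studied in a series of papers how much of it survives in ZFC. In Main Theorem 7.4 we show that all of it does.

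The two tables below compare the results. They concern the atomic models of a countable complete theory with an uncountable atomic model. "Few" means fewer than $2^{\aleph_1}$ models of size $\aleph_1$.

**Known results**

| Assumptions | Conclusion | References |
|---|---|---|
| Few, $2^{\aleph_0}<2^{\aleph_1}$ | $\omega$-stable | [Kei70, Sh75, Sh83] |
| Few | pseudo-minimal types are dense | [BLS16] |
| Few | pcl-small | [LS19] |
| Few | countably many constrained types | [BLS24] |
| Few | every type has an ordinal rank | [BLS25] |
| $\aleph_1$-categorical | a model of size $\aleph_2$ | [Sh75] |
| $\aleph_1$-categorical, a model of size $(2^{\aleph_0})^+$ | $\omega$-stable | [BLS24] |

**New results**

| Assumptions | Conclusion | References |
|---|---|---|
| Few | $\omega$-stable | Main Theorem 7.4 |
| Few | amalgamation in $\aleph_0$, a model of size $\aleph_2$ | Corollary 8.2 |

Neither compactness nor Ehrenfeucht–Mostowski models are available. Starting from a class that is not $\omega$-stable, we produce many models in one of four ways.

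1. Independence fails to have local character, as in atomless Boolean algebras (Section 4).
2. Independent amalgams are not unique, as in the random graph (Section 5).
3. Nearby types can be related in infinitely many ways, as with refining equivalence relations (Section 6).
4. None of these occurs, as in dense linear orders. Then types can be split indefinitely (Section 7).

Several ideas are borrowed. Comparing cuts with and without a first layer above them comes from [Sh75, BLS16, BLS25], and our cells adapt the domination of [BLS25]. Duplicating one independent element at a time comes from [BL19]. Iterated generic ultrapowers are used to count models in [BLa16, BLS16]. The reduction to finding $2^{\aleph_0}$ models is used in [LS19], and limit types are studied in [BLS24]. Ladder coding goes back to Shelah's treatment of unsuperstable theories [Sh90, Chapter VIII].

## 2. Preliminaries

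Fix a complete theory $T$ in a countable language with an infinite atomic model. A *model* is an atomic model of $T$. The countable model is unique and homogeneous, and every countable atomic set embeds elementarily in it.

Tuples are finite unless stated otherwise, and $A,B,C,E,H$ are finite sets. We write $a\equiv_C b$ for equality of types over $C$. To *move* something *over* $C$ is to apply an automorphism fixing $C$. Finite configurations are taken in the countable model. The properties we define for them depend only on their types, so they make sense in every atomic set.

**Definition 2.1.** $S_{at}(M)$ is the set of types $\operatorname{tp}(a/M)$ such that $Ma$ is atomic. The class is *$\omega$-stable* if $S_{at}(M)$ is countable for countable $M$.

**Fact 2.2** (Keisler, Shelah; see [Bal09, Theorem 18.16]). If $2^{\aleph_0}<2^{\aleph_1}$ and the class is not $\omega$-stable, then it has $2^{\aleph_1}$ models of size $\aleph_1$.

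**Fact 2.3** [Bla81]. For every Borel coloring of the injective $m$-tuples from $2^\omega$ in finitely many colors, there is a perfect set on which at most $t(m)=m!(m-1)!$ colors occur.

**Fact 2.4** [Bau84, §7]. For every tree of height and size $\omega_1$, some forcing preserving $\omega_1$ adds a map $h$ from the tree to $\omega$ such that each set $\{t'\ge t:h(t')=h(t)\}$ is a chain. The tree then has at most $\aleph_1$ cofinal branches.

The next object is a simplified $(\omega,1)$-morass, also called a construction scheme.

**Fact 2.5** [Vel84, Tod17]. There are integers $r_k<m_k$, with $m_0=1$ and $m_{k+1}=2m_k-r_k$, and families of $m_k$-element subsets of $\omega_1$, called *$k$-blocks*, with the following properties. Let $\iota_k^0:m_k\to m_{k+1}$ be the inclusion. Let $\iota_k^1$ fix the points below $r_k$ and add $m_k-r_k$ to the others.

1. Every finite subset of $\omega_1$ is included in a block.
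2. Two $k$-blocks meet in an initial segment of both.
3. If $F$ enumerates a $(k+1)$-block in increasing order, then $F\circ\iota_k^0$ and $F\circ\iota_k^1$ enumerate $k$-blocks, its *halves*.

The common left inverse of $\iota^0_k$ and $\iota^1_k$ is called *folding*.

**Observation 2.6.** Let $F'$ be a $j$-block and $F$ a $k$-block, with $j\le k$. Halve $F$ down to level $j$, retaining $\max(F\cap F')$, and apply (2). This shows that $F\cap F'$ is an initial segment of $F'$, and that $F'$ arises from $F$ by repeated halving if $F'\subseteq F$.

Every $\alpha$ lies in a $k$-block $F$, and $(\alpha)_k=F\cap(\alpha+1)$ does not depend on $F$. These sets increase with $k$ and have union $\alpha+1$.

**Definition 2.7.** A *$k$-stage* is a sequence of tuples $\bar c=(c_*,c_0,\dots,c_{m_k-1})$, consisting of a *base* and *layers*. Its *head* at $r$ is $c_{<r}=c_*c_0\dots c_{r-1}$, and its *tail* is $c_{\ge r}$.

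A *double* of $\bar c$ is a $(k+1)$-stage in which both subsequences selected by $\iota_k^0$ and $\iota_k^1$, with the base, have the type of $\bar c$.

A *construction* is a sequence $\langle\bar c^k:k\ge k_0\rangle$ in which $\bar c^{k+1}$ results from a double of $\bar c^k$ by lengthening its tuples. We require $\bar c^{k+1}$ to contain witnesses for all true instances of the first $k$ existential formulas with parameters from that double.

Given a construction, attach to each $k$-block $F$ the type of $\bar c^k$, written in variables $x_{*,n}$ and $x_{F(i),n}$. By Observation 2.6 these types form a directed system. A realization of their union is a model $N$, by the Tarski–Vaught test. We write $N_\alpha$ for the countable set of values of the base variables and of the variables with first index below $\alpha$.

## 3. Coding stationary sets

Let ZFC$^*$ be ZFC without power set, with collection and well-ordering, together with the existence of $V_{\omega+\omega}$. The following refines Hutchinson's theorem on extensions with and without a least new ordinal [Hut76].

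**Proposition 3.1.** Let $\mathfrak M_0$ be a countable transitive model of ZFC$^*$. Declare each $\delta<\omega_1$ to be either *principal* or a *gap*. For principal $\delta$, choose a set $Z_\delta$ which $\mathfrak M_0$ regards as stationary in $\omega_1$. There is a continuous elementary chain $\langle\mathfrak M_\delta:\delta\le\omega_1\rangle$, countable below $\omega_1$, with the following properties. Write $I_\delta$ for the countable ordinals of $\mathfrak M_\delta$, and $I=I_{\omega_1}$.

1. Sets countable in $\mathfrak M_\delta$ gain no elements, and $I_\delta\ne I_{\delta+1}$.
2. If $\delta$ is principal, then $I\setminus I_\delta$ has a least element, which lies in $Z_\delta$.
3. If $\delta$ is a gap, then every $g:I\to I$ in $\mathfrak M_{\omega_1}$ with $g[I_\delta]\subseteq I_\delta$ is dominated on $I_\delta$ by a function in $\mathfrak M_\delta$. Also, $I\setminus I_\delta$ has no least element.

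*Proof.* The last clause follows from domination. Indeed, take a ladder to a least element of $I\setminus I_\delta$, and let $g(\xi)$ be the next point of the ladder after $\xi$. A dominating function in $\mathfrak M_\delta$ has a limit closure point in $I_\delta$, and this would be a limit point of the ladder.

Given $\mathfrak M_\alpha$, we choose an increasing $\omega$-sequence of elements which $\mathfrak M_\alpha$ regards as proper $\sigma$-ideals on $\omega_1$ containing the singletons. To *restrict* to a positive set is to add its complement to the current ideal. By restricting, we decide each subset of $\omega_1$ in $\mathfrak M_\alpha$, and make each function from $\omega_1$ to a countable set constant. Let $\mathfrak M_{\alpha+1}$ be the resulting ultrapower. Łoś's theorem holds, and so does (1).

If $\alpha$ is principal, begin with the nonstationary ideal restricted to $Z_\alpha$. Use only restrictions, and make each regressive function constant. This gives (2).

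For (3), take one further step for each gap $\delta\le\alpha$ and each $F:\omega_1\to{}^{\omega_1}\omega_1$ in $\mathfrak M_\alpha$. Using the current ideal, put
$$X_{\xi,\zeta}=\{x:F(x)(\xi)=\zeta\},\qquad Y_\xi=\{\zeta:X_{\xi,\zeta}\text{ is positive}\}.$$
Let $G(\xi)=\sup Y_\xi$ if $Y_\xi$ is countable, and $0$ otherwise. Whenever $\xi$ and $[F](\xi)$ lie in $I_\alpha$, we will have $[F](\xi)\in Y_\xi$.

- Suppose $\delta=\alpha$. If every $Y_\xi$ is countable, then $G$ is the required bound. Otherwise fix an uncountable $Y_\xi$. Enlarge the ideal by declaring $X$ null when $X\cap X_{\xi,\zeta}$ is null for all but countably many $\zeta\in Y_\xi$. This ensures $[F](\xi)\notin I_\delta$.
- Suppose $\delta<\alpha$. If there are $\xi\in I_\delta$ and $\zeta\in Y_\xi\setminus I_\delta$, restrict to $X_{\xi,\zeta}$. Otherwise $G[I_\delta]\subseteq I_\delta$, because $I_\alpha\setminus I_\delta$ has no least element. The inductive hypothesis then bounds $G$, and this bound serves for $[F]$. ∎

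**Observation 3.2.** Suppose $\mathfrak M_0$ contains a model $N$ which it regards as uncountable, written as the union of a continuous chain of countable sets $N_\gamma$. The interpretation of $N$ in $\mathfrak M_{\omega_1}$ is a model of size $\aleph_1$.

We will make the choices in Proposition 3.1 depend on a set $S\subseteq\omega_1$, and call this model $N^S$. It is filtered by the sets $N^S_\delta=\bigcup_{\gamma\in I_\delta}N_\gamma$, and any isomorphism respects such filtrations on a club. To obtain $2^{\aleph_1}$ models, it suffices to show that $N^S\not\cong N^{S'}$ whenever $S\setminus S'$ is stationary.

Unless stated otherwise, $\mathfrak M_0$ is the collapse of a countable elementary submodel of a large $H(\chi)$ containing the relevant objects.

## 4. Large types and independence

**Until Main Theorem 7.4, assume that the class is not $\omega$-stable and has fewer than $2^{\aleph_1}$ models of size $\aleph_1$.** By Fact 2.2, $2^{\aleph_0}=2^{\aleph_1}$.

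**Definition 4.1.** A *notion* is a family $\mathcal W$ of pairs $(w,C)$, with $w$ of a fixed length, such that:

1. $\mathcal W$ is invariant under automorphisms and closed under shrinking $C$.
2. If $(w,C)\in\mathcal W$ and $C\subseteq C'$, then $(w',C')\in\mathcal W$ for some $w'\equiv_Cw$.

We call $w$ *$\mathcal W$-large over* a set $X$ if $(w,C)\in\mathcal W$ for all finite $C\subseteq X$. A member $(w,C)$ is *isolated* in $\mathcal W$ if, for every $C'\supseteq C$, the type of $w'$ over $C'$ in (2) is unique.

Any union of notions for tuples of the same length is a notion. Fix a length for which $S_{at}(M)$ is uncountable, and define notions for tuples of that length as follows.

- $\mathcal L_0$ consists of all pairs.
- $\mathcal L_{\xi+1}$ is the largest notion consisting of non-isolated members of $\mathcal L_\xi$.
- At limits, take the largest notion included in the intersection.

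This Cantor–Bendixson process stops at a countable ordinal, at a notion $\mathcal L$ with no isolated members. *Large* will mean $\mathcal L$-large.

We check that $\mathcal L\neq\emptyset$. For $\operatorname{tp}(d/M)\in S_{at}(M)$, the conjugates of the pairs $(d,C)$ with $C\subseteq M$ form a notion. If it is included in $\mathcal L_\xi$ but not in $\mathcal L_{\xi+1}$, then $\operatorname{tp}(d/M)$ is determined by $\xi$ and one isolated pair. Only countably many types arise in this way.

**Definition 4.2.** Let $\mathcal W$ be a notion. An *obstruction* for $w$ is a quadruple $(C,d,H,\xi)$ such that:

1. $Cd\subseteq H$, $(w,H)\in\mathcal W$ and $(d,C)\in\mathcal L_\xi$.
2. No $d'\equiv_{Cw}d$ satisfies both $(d',H)\in\mathcal L_\xi$ and $(w,Hd')\in\mathcal W$.

We call $w$ *firm over* $A$ if $(w,A)\in\mathcal W$ and no obstruction has $C\supseteq A$.

**Proposition 4.3.** If $(w_0,B)\in\mathcal W$, then $w_0$ is firm over some $A\supseteq B$.

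*Proof.* Suppose not. Call $w$ *full* over a set $X$ if:

- (a) $w$ is $\mathcal W$-large over $X$.
- (b) Each finite subset of $X$ is included in $C$ for some obstruction $(C,d,H,\xi)$ with $H\subseteq X$.
- (c) For $C\subseteq X$, a type $\operatorname{tp}(y/Cw)$ is realized in $X$ provided that, for every finite $E\subseteq X$, it has a realization $y'$ with $(w,Ey')\in\mathcal W$.

No obstruction has $w\subseteq C$, so a full $w$ is not contained in $X$. We will construct $N$ and a stationary, co-stationary $Z$ such that $N$ contains a tuple full over $N_\delta$ exactly when $\delta\in Z$.

This suffices. In Proposition 3.1 make every $\delta$ principal, using $Z$ for $\delta\in S$ and its complement otherwise. Then $N^S$ contains a tuple full over $N^S_\delta$ exactly when $\delta\in S$. This gives $2^{\aleph_1}$ models, a contradiction.

Distinct ordinals have distinct positions in $k$-blocks for large $k$. So, at some level $k_0$, two positions are each occupied stationarily often. Let $Z$ consist of the ordinals occupying one of them. A position at a level $k\ge k_0$ is *special* if it folds to this one.

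A *stack over* $C$ is a sequence of tuples $s_0,\dots,s_n$, called *parts*. Each $s_i$ has a marked subtuple, which is large over $Cs_{<i}$ for a notion assigned to that part. By Definition 4.1(2), a stack over $C$ can be moved over $C$ to a stack over any given $C'\supseteq C$.

In our stages, the entries of each layer are divided into an ordered list of parts, and all the parts together form a stack over the base. At level $k_0$ the base is $B$, and each layer is one $\mathcal W$-large realization of $\operatorname{tp}(w_0/B)$. To double a stage, move a copy of its tail over its head so that it becomes a stack over the entire stage.

If the tail at $r$ is a stack over $H\supseteq c_{<r}$, we may *add $H$ to the head*, by putting it in the last part of the head or in the base. Witnesses are put in the last part of the stage. After the $k$-th doubling, we also perform the following tasks for each position $r$.

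*Special $r$.* Let $w$ be the original marked tuple of layer $r$. Any $H\supseteq c_{<r}$ with $(w,H)\in\mathcal W$ can be added to the head, after moving it over $c_{\le r}$ to accommodate the later parts. Add an obstruction whose first component includes the head. For the first $k$ formulas $\varphi(w,\bar u,y)$ and all $\bar u$ now in the head, add a solution whenever this is possible with $w$ remaining $\mathcal W$-large.

*Other $r$.* Consider in turn each tuple $w$ of entries of the double.

1. If the tail is a stack over some $H\supseteq c_{<r}$ with $(w,H)\notin\mathcal W$, add $H$ to the head.
2. Otherwise, look for an obstruction $(C,d,H,\xi)$ for $w$ such that $c_{<r}\subseteq C$ and the tail is a stack over $H$. If there is one, add $C$ to the head. Make $H$ the new first part of layer $r$, with marked tuple $d$ and notion $\mathcal L_\xi$.

For $\delta\in Z$, the marked tuple of layer $\delta$ is full over $N_\delta$ by construction.

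Suppose $\delta\notin Z$ and $w$ is full over $N_\delta$. Consider a block containing $\delta$ at which $w$ was treated, and let $\sigma$ be the tail at $\delta$ at that moment. The order of parts is never changed, so $\sigma$ is a stack over every finite subset of $N_\delta$. By (a), case (1) did not apply. By (b), case (2) inserted an obstruction $(C,d,H,\xi)$ with $C\subseteq N_\delta$.

For finite $E\subseteq N_\delta$, the sequence $(H,\sigma)$ is a stack over $E$. Hence $(d,E)\in\mathcal L_\xi$. Since (1) did not apply, also $(w,EH)\in\mathcal W$. By (c), there is $d_0H_0\equiv_{Cw}dH$ in $N_\delta$. Then $(C,d_0,H_0,\xi)$ is an obstruction, but $d$ violates Definition 4.2(2) for it. ∎

**Proposition 4.4.** Suppose $w$ is firm over $C$ for $\mathcal W$, and $(w,Cd)\in\mathcal W$. If $(d,C)\in\mathcal L_\xi$, then $(d,Cw)\in\mathcal L_\xi$.

*Proof.* Let $\mathcal K_\xi$ consist of all $(d,E)$ with $E\subseteq Cw$, where $\mathcal W,w,C,d$ satisfy these hypotheses.

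First, $\mathcal K_\xi$ is a notion. Given a tuple $y$, regard $wy$ as large over a set whenever $w$ is $\mathcal W$-large over it. By Proposition 4.3, $wy$ is firm over some $H\supseteq Cd$. Since $(C,d,H,\xi)$ is not an obstruction for $w$, there is $d'\equiv_{Cw}d$ with $(d',H)\in\mathcal L_\xi$ and $(w,Hd')\in\mathcal W$. Thus $(d',Hwy)\in\mathcal K_\xi$.

We prove $\mathcal K_\xi\subseteq\mathcal L_\xi$ by induction. Only the successor step needs an argument. Suppose $(d,C)\in\mathcal L_{\xi+1}$, but $(d,Cw)$ is isolated in $\mathcal L_\xi$. Choose $w^*\equiv_{Cd}w$ with $(w,Cdw^*)\in\mathcal W$. Then $(d,Cw^*)$ is isolated in $\mathcal L_\xi$, and $w$ is firm over $Cw^*$.

By firmness over $C$, choose $d'\equiv_{Cw}d$ with $(d',Cw^*)\in\mathcal L_{\xi+1}$ and $(w,Cw^*d')\in\mathcal W$. By induction, both $d$ and $d'$ are $\mathcal L_\xi$-large over $Cw^*w$. Isolation gives $d\equiv_{Cw^*w}d'$. Hence $(d,Cw^*)\in\mathcal L_{\xi+1}$, a contradiction. ∎

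Apply Proposition 4.3 to $\mathcal L$ itself, obtaining $d_0$ firm over $A_0$. Let $D$ be the set of realizations of $\operatorname{tp}(d_0/A_0)$. From now on, parameter sets include $A_0$.

**Definition 4.5.** A sequence $\bar e$ from $D$ is *independent over* $X$ if each $e_i$ is large over $Xe_{<i}$.

A *cell over* $A$ is a tuple $a$ containing a distinguished nonempty sequence $\bar e$ from $D$, its *basis*, such that $\bar e$ is independent over $A$ and:

> if $C\supseteq A$, $f\in D$ and $\bar ef$ is independent over $C$, then $f$ is large over $Ca$.

A cell is *free over* $X$ if its basis is independent over $X$. Several cells are *jointly free* if their concatenated bases are independent.

An independent sequence is a cell, with itself as basis. A sequence independent over $C$ can be moved over $C$ to be independent over any larger finite set. Equivalently, that set can be moved over $C$.

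**Lemma 4.6.**

1. Independence does not depend on the order of the sequence.
2. If $a$ contains a nonempty $\bar e$ that is independent over $B$, then $a$ is a cell with basis $\bar e$ over some $A\supseteq B$.
3. Let $a$ be a cell over $A\subseteq C$ with basis $\bar e$. If $\bar e\bar g$ is independent over $C$, then $a$ is a cell over $C$, and $\bar g$ is independent over $Ca$.
4. Suppose each $a_i$ is a cell over a subset of $Ca_{<i}$, and the $a_i$ are jointly free over $C$. Then each $a_i$ is a cell over $Ca_{<i}$, and their concatenation is a cell over $C$.
5. If $dd'$ is independent over $B$, then it is independent over some $C\supseteq B$ with $d\not\equiv_Cd'$.

*Proof.* Proposition 4.4 allows adjacent terms to be exchanged, giving (1). For (2), apply Propositions 4.3 and 4.4 to $aA_0$, with the notion saying that $\bar e$ is independent. For (3), apply the definition of a cell over $Cg_{<i}$ for each $i$. Repeated use of (3) gives (4).

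Suppose (5) fails. We show that $(d,Bd')$ is isolated in $\mathcal L$, a contradiction. Let $x_1,x_2$ realize $\operatorname{tp}(d/Bd')$ and be large over $C\supseteq Bd'$. After moving $x_2$ over $C$, assume that $x_1x_2$ is independent over $C$. By (1), $d'$ is large over $Bx_1x_2$. Choose $y\equiv_{Bx_1x_2}d'$ large over $Cx_1x_2$. Each $x_iy$ is independent over $C$ and has the type of $dd'$ over $B$. Hence $x_1\equiv_Cy\equiv_Cx_2$. ∎

## 5. Uniqueness of amalgams

**Proposition 5.1.** Let $a,b$ be jointly free cells over $A$. There is $C\supseteq A$, over which they are jointly free, with the following property: whenever $a'\equiv_Ca$ and $b'\equiv_Cb$ are jointly free over $C$, we have $a'b'\equiv_Aab$.

The proof occupies this section. Suppose it fails, and let $\theta(x,y)$ isolate $\operatorname{tp}(ab/A)$. By homogeneity:

> $(\dagger)$ If $\theta(a',b')$ holds and $a',b'$ are jointly free over $C\supseteq A$, then $a'$ can be moved over $C$ so that it remains free over $Cb'$ and $\theta(a',b')$ fails.

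Define a graph on each $m_k$. On $m_0$ it is empty. On $m_{k+1}$ it consists of the two copies of the preceding graph and one new edge $\{r_k,m_k\}$. Through the blocks, these determine a graph on $\omega_1$. Write $i\unlhd j$ if $i=j$, or if $i<j$ and they are adjacent. Let $L_\beta$ be the set of neighbors of $\beta$ below $\beta$.

The number $\max((\beta)_k\setminus\{\beta\})$, taken as $-1$ for the empty set, increases at step $k$ exactly when $\beta$ has position $m_k$ in a $(k+1)$-block. Exactly then $L_\beta$ gains an element, which lies above the old maximum. Thus $L_\beta\cap\gamma$ is finite for $\gamma<\beta$, and $L_\beta$ is cofinal in $\beta$ when $\beta$ is a limit.

Call a stage a *tower* if each layer $c_i$ is a cell over $c_{<i}$.

**Lemma 5.2.** A tower can be lengthened, keeping its bases, to a tower containing any given finite set.

*Proof.* We prove the following by induction on $r$. If $C\supseteq c_{<r}$ and the layers of the tail are jointly free over $C$, then the head can be lengthened to include $C$.

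For $r=0$, use Lemma 4.6(4). For $r+1$, choose $C'\supseteq c_{<r}$ over which $c_rC$ is a cell with the basis of $c_r$. Move $C'$ over $C$ so that the later layers are jointly free over $CC'$. Apply the inductive hypothesis to $C'$, replace $c_r$ by $c_rC$, and use Lemma 4.6(4). ∎

We construct towers, starting with base $A$ and the single layer $ab$. Every layer $i$ then begins with a copy $a_ib_i$ of $ab$. We maintain
$$\theta(a_i,b_j)\iff i\unlhd j.\tag{$\theta$}$$

Each entry of a stage has a *support*. Entries of the base have empty support. An entry first introduced in layer $i$ has support $\{0,\dots,i\}$, and supports are copied by the maps $\iota^\epsilon_k$. In particular, $a_ib_i$ has support $\{i\}$. Any construction of towers satisfies:

> (S) If $t\notin U\subseteq m_k$, the entries of layer $t$ whose supports miss $U$ form a cell, with the basis of that layer, over some set of earlier entries whose supports miss $U$.

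If $U$ misses $\{0,\dots,t\}$, this is the definition of a tower. Otherwise only inherited entries qualify, and (S) follows by induction on $k$.

**Lemma 5.3.** The tower $\bar c^k$ has a double which is a tower, satisfies $(\theta)$, and has the following property. Let $x,y$ be tuples of entries of $\bar c^k$. Suppose no $i\in\operatorname{supp}x$ and $j\in\operatorname{supp}y$ with $i,j\ge r_k$ are equal or adjacent. Then the left copy of $x$, together with the right copy of $y$, has the type of $xy$.

*Proof.* Start with two identical copies $L,R$ of $\bar c^k$. We separate their layers one at a time, for $i=m_k-1,\dots,r_k$. Before step $i$ they share the base and the layers up to $i$. Their bases, with shared layers counted once, are always jointly independent over $c_*$.

At step $i$, let $U=\{j:i\unlhd j\}$. Let $L_0,R_0$ consist of the entries whose supports omit $i$. Let $L_1,R_1$ consist of those whose supports miss $U$. The freeness assertions below follow from (S) and Lemma 4.6(3),(4).

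Put $b_i^L=b_i$. Choose $b_i^R\equiv_{L_0R_0a_i}b_i$ free over $L_0R_0a_ib_i$.

To find $a_i^L$, start with $a_i$ and treat each $j\in U$ in turn. The current tuple and $b_j^R$ are jointly free over
$$L_0\,R_1\,b_i^L\cup\{b^R_{j'}:j'\in U\setminus\{j\}\}.$$
Use $(\dagger)$ over this set to make $\theta(a_i^L,b_j^R)$ false. Omit this change in the one case $i=j=r_k$. Finally, move the result over $L_0R_1b_i^L\{b_j^R:j\in U\}$ so that it is free over everything chosen so far. We have $a_i^Lb_i^L\equiv_{L_0R_1}a_ib_i$.

Symmetrically, and with no omitted case, find $a_i^R$ free over everything chosen so far. It satisfies $a_i^Rb_i^R\equiv_{R_0L_1}a_ib_i$ and $\neg\theta(a_i^R,b_j^L)$ for $j\in U$.

Move $L$ over $L_0R_1$, taking $a_ib_i$ to $a_i^Lb_i^L$. Likewise move $R$ over $R_0L_1$. This completes step $i$.

The result is a tower by Lemma 4.6(4), and the choices give $(\theta)$. Consider $x$ in $L$ and $y$ in $R$ as in the statement. At step $i$, either both supports omit $i$, or one of them misses $U$. In the first case neither tuple moves. In the second, one tuple is fixed and the other is moved over it. So their joint type never changes. ∎

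Alternating Lemmas 5.3 and 5.2 gives a model $N$. A *name* is a tuple of its variables, and it has a finite support in $\omega_1$. If a name belongs to the type attached to a $k$-block, the corresponding tuple of entries of $\bar c^k$ is its *$k$-address*. The *pattern* of two finite sets records, for their increasing enumerations, which pairs are equal and which are adjacent.

**Lemma 5.4.** Suppose the names $x,y$ belong to one $k$-block and $x^*$ has the same $k$-address as $x$. If $\operatorname{supp}x^*$ and $\operatorname{supp}x$ have the same pattern with $\operatorname{supp}y$, then $x^*y\equiv xy$.

*Proof.* Take a block including both $k$-blocks, and fold the addresses of $x^*$ and $y$ down to level $k$. We arrive at the addresses of $x$ and $y$. Folding preserves equality and sends adjacent points to adjacent or equal points. By hypothesis, therefore, no step changes the pattern.

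At each step, each tuple lies in one of the two copies of the preceding stage. If they lie in the same copy, their joint type is preserved. Otherwise Lemma 5.3 applies, since an equal or adjacent pair in the folded tail would have changed the pattern. ∎

*Proof of Proposition 5.1.* Form $N^S$ with $\delta$ principal for $\delta\in S$ and a gap otherwise. Suppose $f:N^S\cong N^{S'}$ and $S\setminus S'$ is stationary. Write $I'$ for the countable ordinals on the $S'$ side. Let $Y=\{f(a_\gamma):\gamma\in I\}$, and choose a name for each member of $Y$.

For finite $R\subseteq I'$ and each $k$, classify the members of $Y$ having a $k$-address by that address and by the pattern of their support with $R$. For fixed $R$ there are countably many classes. Choose $\delta(R)$ so that $N^{S'}_{\delta(R)}$ includes each countable class and infinitely many members of each uncountable class.

Choose a limit $\delta\in S\setminus S'$ such that:

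- $f[N^S_\delta]=N^{S'}_\delta$;
- $\delta(R)<\delta$ for all finite $R\subseteq I'_\delta$;
- the names of the members of $Y\cap N^{S'}_\delta$ have supports in $I'_\delta$.

Let $\beta=\min(I\setminus I_\delta)$, and let $y$ name $f(b_\beta A)$. The members of $Y\cap N^{S'}_\delta$ related to $y$ by $\theta$ form the set $W=\{f(a_\gamma):\gamma\in L_\beta\}$. It is infinite, but has finite intersection with each $N^{S'}_{\delta'}$ for $\delta'<\delta$.

Since $\delta$ is a gap for $S'$, the following set is finite:
$$R=I'_\delta\cap\Big(\operatorname{supp}y\cup\bigcup\{L_\gamma:\gamma\in\operatorname{supp}y\setminus I'_\delta\}\Big).$$
For subsets of $I'_\delta$, the pattern with $R$ determines the pattern with $\operatorname{supp}y$.

Take $x\in W$ outside $N^{S'}_{\delta(R)}$, and $k$ such that $x,y$ belong to one $k$-block. The class of $x$ is uncountable, so infinitely many of its members lie in $N^{S'}_{\delta(R)}$. By Lemma 5.4 they all belong to $W$, which is impossible. Thus there are $2^{\aleph_1}$ models, contrary to our assumption. ∎

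## 6. Finitely many colors

**Definition 6.1.** Fix $n$ and $B$. A *shape* is a type $\operatorname{tp}(\bar d'\bar d''y/B)$, where $\bar d',\bar d''\in D^n$ and $\bar d'\bar d''$ is independent over $By$. Shapes obtained by lengthening $y$ are its *refinements*.

Two shapes are *compatible* if they have realizations $\bar d'\bar d''y_0$ and $\bar d'\bar d''y_1$ with $\bar d'\bar d''$ independent over $By_0y_1$. A shape is an *atom* if any two of its refinements are compatible. Compatibility is an equivalence relation on atoms, and its classes are the *colors over $B$*.

A color is *seen at* $(\bar d,C)$ if it contains an atom $\operatorname{tp}(\bar d'\bar d''y/B)$ with $C\subseteq y$ and $\bar d'\equiv_C\bar d''\equiv_C\bar d$.

Suppose $\bar d'\bar d''$ is independent over a model $M\supseteq B$, and some $y\subseteq M$ gives an atom. The color of that atom does not depend on $y$. We call it the *color of the pair over $M$*, and call $y$ a *witness*.

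**Lemma 6.2.** Every shape has a refinement which is an atom.

*Proof.* Otherwise, build a binary tree of refinements with incompatible siblings, so that along each branch the tuples $y$ enumerate a model. This gives $2^{\aleph_0}$ nonisomorphic configurations $(M,B,\operatorname{tp}(\bar d'\bar d''/M))$.

For each configuration, build a continuous $\omega_1$-chain of countable models which realizes a copy of it over every member. A model with a fixed filtration realizes at most $\aleph_1$ configurations over the members of that filtration. We obtain $2^{\aleph_0}=2^{\aleph_1}$ models, a contradiction. ∎

**Proposition 6.3.** If $\bar d$ is independent over $B_1\supseteq B$, then it is independent over some $C\supseteq B_1$ such that only finitely many colors over $B$ are seen at $(\bar d,C)$.

For the proof we need models assembled from Cohen reals.

Given a countable model $M$ and a length for $\bar e$, let $\mathbb P(M)$ consist of the types $\operatorname{tp}(\bar ea/C)$ with $C\subseteq M$ and $\bar e$ independent over $C$. Extensions lengthen $a$ and enlarge $C$. Any finite superset of $C$ can be moved over $C$ into $M$, so the conditions in which $\bar ea$ is a cell over $C$ are dense.

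Let $\mathfrak N$ be a countable transitive model of ZFC$^*$ containing these data. An $\mathfrak N$-generic filter describes $\bar e$ and an enumeration of a model $K\succ M$ containing it. We say that $K$ is *generic over $(\mathfrak N,M)$* with basis $\bar e$.

**Lemma 6.4.** Let $K_1$ be generic over $(\mathfrak N,M)$.

1. A model generic over $(\mathfrak N[K_1],K_1)$ is generic over $(\mathfrak N,M)$, with the concatenated basis.
2. Let $K_2$ be generic over $(\mathfrak N_1,M)$, where $\mathfrak N_1\supseteq\mathfrak N[K_1]$. There is a unique joint type for $K_1,K_2$ over $M$ which is atomic and makes their bases jointly independent.
3. In (2), force over $\mathfrak N_1[K_2]$ with the atomic types of finite tuples over finite subsets of $K_1K_2$. The resulting model $K\supseteq K_1K_2$ is generic over $(\mathfrak N_1,K_1)$, with the basis of $K_2$.

*Proof.* (1) Let $\mathcal D\in\mathfrak N$ be dense in the forcing for the concatenated basis, and let $\operatorname{tp}(\bar fc/E)\in\mathbb P(K_1)$. Consider any condition $\operatorname{tp}(\bar ea/C)$ for $K_1$ which is a cell and in which $E$ occurs.

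Move $\bar fc$ over $E$ so that $\bar f$ is independent over $C\bar ea$, and append $a$ to $c$. Extend the resulting type to $\operatorname{tp}(\bar e\bar fc^+/C^+)\in\mathcal D$. By Lemma 4.6(3), $\bar f$ is independent over $C^+\bar ea$. By genericity, $K_1$ satisfies one of the conditions $\operatorname{tp}(\bar ea/C^+)$ obtained in this way. Hence $\operatorname{tp}(\bar fc/E)$ has an extension meeting $\mathcal D$.

(2) By Lemma 4.6(3), joint independence amounts to independence of the basis of $K_2$ over $K_1$. Say that a condition over $C\subseteq M$ *decides* a type over $E\subseteq K_1$ if all its realizations with basis independent over $CE$ have that type. We claim:

> If $b$ is a cell over $C\subseteq M$, free over $E$, where $C\subseteq E\subseteq K_1$, then some extension of $\operatorname{tp}(b/C)$ in $\mathbb P(M)$ decides $\operatorname{tp}(b/E)$.

Indeed, take any condition $\operatorname{tp}(a/C_1)$ for $K_1$ which is a cell containing $E$, with $C\subseteq C_1$. Move $b$ over $E$ so that it is free over $C_1a$. Apply Proposition 5.1, and move the resulting parameter set into $M$ over $C_1$. This extends the condition to one forcing the claim.

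By the claim, the generic filter for $K_2$ decides the type of each of its tuples over each finite subset of $K_1$. These decisions are coherent, because a condition can be realized with its basis independent over any given finite set. This proves (2).

(3) Let $\mathcal D\in\mathfrak N_1$ be dense in $\mathbb P(K_1)$. Consider a condition $\operatorname{tp}(c/Eb)$, where $E\subseteq K_1$, and $b$ consists of the basis $\bar e$ and an initial segment of $K_2$. We may assume that the entries of $b$ occur in $c$. Fix a condition in the filter for $K_2$ deciding $\operatorname{tp}(b/E)$.

Take any extension $\operatorname{tp}(b_1/C_1)$ of it which is a cell, and realize it freely over $C_1E$. The appropriate initial segment realizes $\operatorname{tp}(b/E)$, so we can choose $c$ accordingly. Extend $\operatorname{tp}(\bar ec/C_1E)$ to some $\operatorname{tp}(\bar ec^+/E^+)\in\mathcal D$, moving $b_1$ along with $\bar ec$. By the claim, an extension of $\operatorname{tp}(b_1/C_1)$ decides $\operatorname{tp}(b_1/E^+)$.

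Genericity of $K_2$ now gives a member of $\mathcal D$ which extends $\operatorname{tp}(\bar ec/E)$ and agrees with the actual type of $b$ over $K_1$. It yields the required extension of $\operatorname{tp}(c/Eb)$. ∎

*Proof of Proposition 6.3.* Suppose it fails. There are countably many types of pairs $(\bar d,C)$ over $B_1$, and each relevant one gives an infinite set of colors. Choose a map $\nu$ from colors to $2^\omega$ under which each of these sets has dense image. Fix a countable $M\supseteq B_1$, and a countable transitive $\mathfrak M\models$ ZFC$^*$ containing all these data.

*Step 1: a model from labels.* Let $\Lambda$ be the family of initial segments of blocks. By Observation 2.6 it is directed, closed under intersection, and contains all singletons.

Suppose $u\in\Lambda$ has at least two elements and maximum $\alpha$. Let $v=u\setminus\{\alpha\}$, and let $w$ be the largest $(\alpha)_j$ properly included in $u$. Then $u=v\cup w$, and every member of $\Lambda$ properly included in $u$ is included in $v$ or $w$.

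Suppose we are given distinct *labels* $\eta_u\in\omega^\omega$ for nonempty $u\in\Lambda$, any finitely many of which are mutually Cohen over $\mathfrak M$. Put $\mathfrak M_u=\mathfrak M[\eta_v:v\subseteq u]$. We read a Cohen real as a generic filter on an enumerated countable poset, using its entries to select successive extensions. Define models $M_u\in\mathfrak M_u$ as follows.

- $M_\emptyset=M$.
- $M_{\{\alpha\}}$ is the generic extension of $M$ given by $\eta_{\{\alpha\}}$, below the condition $\operatorname{tp}(\bar d/B_1)$. Call its basis $\bar d_\alpha$.
- For $u=v\cup w$ as above, amalgamate $M_v$ and $M_w$ over $M_{v\cap w}$ by Lemma 6.4(2). Use $\eta_u$ for the forcing in Lemma 6.4(3).

Inductively, for $s\subsetneq u$ in $\Lambda$, the model $M_u$ is generic over $(\mathfrak M_s,M_s)$ with basis $(\bar d_\alpha)_{\alpha\in u\setminus s}$. At the third clause, $\mathfrak M_v$ and $\mathfrak M_w$ are mutually generic extensions of $\mathfrak M_{v\cap w}$. So Lemma 6.4(3) applies on both sides, and Lemma 6.4(1) handles smaller $s$.

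Let $N=\bigcup_uM_u$ and $N_\delta=\bigcup_{u\subseteq\delta}M_u$. The $\bar d_\alpha$ with $\alpha\ge\delta$ are jointly independent over $N_\delta$.

*Step 2: colors are Borel functions of labels.* The diagram of $M_u$ is a Borel function of the labels $\eta_v$ with $v\subseteq u$. The function depends only on the isomorphism type of the ordered set $u$ with its subsets from $\Lambda$.

Let $u,u'$ be incomparable, with intersection $r$, and suppose $u\cap\delta=u'\cap\delta=s$. The joint type of $M_u,M_{u'}$ in $N$ is the unique one of Lemma 6.4(2), so it too is a Borel function of their labels. Suppose $x\subseteq M_u$ and $x'\subseteq M_{u'}$ have a color over $N_\delta$, relative to a copy $B'\subseteq M_s$ of $B$. We claim that there is a witness in $M_s$.

By Lemma 6.4, $M_uM_{u'}$ lies in a model generic over $(\mathfrak M_s,M_s)$, with basis $\bar e=(\bar d_\alpha)_{\alpha\in(u\cup u')\setminus s}$. So some finite $C\subseteq M_s$ either includes a witness, or has no finite superset which includes a witness and over which $\bar e$ is independent. The second alternative is impossible, since $\bar e$ is independent over $N_\delta$.

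Consequently, there is a countable list of Borel functions $g$ into $2^\omega$, fixed before the labels are chosen, such that the $\nu$-value of this color is
$$g(\bar\eta_r,\ \bar\eta_{u,r},\ \bar\eta_{u',r}).$$
Here $\bar\eta_r$ lists the labels of subsets of $r$, and $\bar\eta_{u,r}$ lists the remaining labels of subsets of $u$. The function $g$ depends only on the finite isomorphism types, with $r$ and $s$ marked, and on the places of $B',x,x'$ in the enumerations.

*Step 3: choosing the labels.* Fix $z\in2^\omega$. We build a binary tree of Cohen conditions, read as conditions in $\mathbb P(M)$.

To split a condition $\operatorname{tp}(\bar da/C)$ at depth $k$, choose a color seen at $(\bar d,C)$ whose $\nu$-value extends $z\restriction k$. Let $\bar d'\bar d''y$ exhibit this. By Proposition 5.1, enlarge $y$ to $C'$ so that the separate types of $\bar d',\bar d''$ over $C'$, together with independence, determine their joint type over $y$. Move $C'$ into $M$ over $C$. The two separate types give two extensions of the condition.

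Interleave these splittings with extensions ensuring mutual genericity. The branches form a compact perfect set $P_0$. For two labels splitting at depth $k$, the corresponding bases, in the order of the splitting, have a color whose value extends $z\restriction k$.

We shrink $P_0$ to a perfect set $P$ by fusion. At step $k$ we have disjoint perfect pieces $Q_j$ of diameter at most $2^{-k}$. For each of the first $k$ functions $g$, say of arity $m$, we arrange that the first $k$ digits of $g$ take at most $t(m)$ values on the injective tuples in each product of pieces.

To do this, choose homeomorphisms $f_j:2^\omega\to Q_j$. Color an injective tuple $\bar\zeta$ by the finite function
$$\bar j\longmapsto g(f_{j_1}\zeta_1,\dots,f_{j_m}\zeta_m)\restriction k.$$
Apply Fact 2.3, choose disjoint perfect subsets $Z_j$ of the resulting set, and replace $Q_j$ by $f_j[Z_j]$.

At each point of $P^m$, the function $g$ now has at most $t(m)$ accumulation values along injective tuples from $P$. Choose all labels in $P$, and call the resulting model $N_z$.

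*Step 4: counting.* Call $z'\in2^\omega$ a *limit at $\delta$* if there are a copy $B'\subseteq N_\delta$ of $B$ and an uncountable set $Y$ of tuples with the following property. Every uncountable subset of $Y$ contains pairs of distinct tuples whose colors over $N_\delta$ have values arbitrarily close to $z'$. The tuples $\bar d_\alpha$, $\alpha\ge\delta$, show that $z$ is a limit of $N_z$ at every $\delta$.

We show that $N_z$ has at most $\aleph_1$ limits altogether. Let $Y$ witness that $z'$ is one. Place each member of $Y$ in some $M_u$. Thin out so that these $u$ form a $\Delta$-system with root $r$, and all the finite data of Step 2 are constant. Choose a remaining $u$ such that $\bar\eta_{u,r}$ is a condensation point of the other label tuples. Then $z'$ is an accumulation value of some $g$ at $(\bar\eta_r,\bar\eta_{u,r},\bar\eta_{u,r})$. There are only $\aleph_1$ such values.

If $N_z\cong N_{z'}$, then $z'$ is a limit of $N_z$. Hence there are $2^{\aleph_0}=2^{\aleph_1}$ isomorphism types, a contradiction. ∎

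## 7. Limit types and the main theorem

Let $\bar d$ be independent over $B$. A family of finite sets, invariant over $B\bar d$, is *dense for $\bar d$ over $B$* if every $C\supseteq B$ over which $\bar d$ is independent is included in a member over which $\bar d$ is independent. A dense family for a subtuple can be met while keeping the whole tuple independent: move the new set over $C$ and that subtuple.

Such families are coded by sets of formulas. We consider only those coded in one fixed countable elementary submodel of $H(\chi)$ containing our data.

**Definition 7.1.** A *system* over a countable model $M$ is a nonempty countable $J\subseteq D$ such that:

1. $MJ$ is atomic and $J$ is independent over $M$.
2. For all finite $\bar d\subseteq J$ and $B\subseteq M$, the model $M$ includes a member of each dense family for $\bar d$ over $B$.

Systems exist, by meeting countably many dense families. They are preserved under countable increasing unions. By Lemma 4.6(5), distinct members of a system have distinct types over $M$.

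**Lemma 7.2.** Let $J=\{d_i\}_i$ be a system over $M$. There are $M'\succ M$ and new tuples $d_i''$ such that $J\cup\{d_i''\}_i$ is a system over $M'$, and $d_i''$ has the type of $d_i$ over $M\cup(J\setminus\{d_i\})$.

*Proof.* Write $\bar d\restriction n$ for the first $n$ members of $J$. Call a shape $\operatorname{tp}(\bar d'\bar d''y/B)$, with $B\subseteq M$, *persistent* if the following holds. For every finite $C$ with $B\subseteq C\subseteq M$, it has a realization such that $\bar d'\bar d''$ is independent over $Cy$ and
$$\bar d'\equiv_C\bar d''\equiv_C\bar d\restriction n.$$
The empty shape is persistent. We show that a persistent shape extends to a persistent shape for any $n'\ge n$ with $n'\le|J|$ and any $B'\supseteq B$ in $M$, while meeting one prescribed dense family.

By Proposition 6.3, $M$ includes a set $C_0\supseteq B'$ such that only finitely many colors over $B'$ are seen at $(\bar d\restriction n',C_0)$. Let $C_0\subseteq C_1\subseteq\cdots$ exhaust $M$. For each $i$, take a realization witnessing persistence for $C_i$. Add the new coordinates to $\bar d'$ and then to $\bar d''$, each time moving them to be independent over everything already present. Lengthen $y$ to include $C_i$ and to meet the dense family. By Lemma 6.2, lengthen it further to obtain an atom over $B'$.

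Infinitely many of these atoms have the same color. The first of them is compatible with all the others, so it is persistent.

Repeat this $\omega$ times, exhausting $M$, $J$ and the dense families. These include the families that add witnesses to formulas. The union of the shapes describes a model $M'$ and a system $\{d_i',d_i''\}_i$ over it, with both sequences realizing $\operatorname{tp}(J/M)$. Identify $d_i'$ with $d_i$.

For each finite $B\subseteq M$ and $\bar g\subseteq J\setminus\{d_i\}$, the model $M$ includes a set as in Proposition 5.1 for $d_i,\bar g$ over $B$. Hence $d_i''\equiv_{B\bar g}d_i$. ∎

**Lemma 7.3.** If $J\cup\{e\}$ is a system over $M$, with $e\notin J\neq\emptyset$, then $J$ is a system over some $M'\supseteq Me$.

*Proof.* We build increasing types $\operatorname{tp}(a\bar d/C)$, where $C\subseteq M$, $\bar d\subseteq J$, and $a$ is a cell over $C$ with basis $e$. The restriction to $e\bar d$ is always its actual type over $C$. We may enlarge $C$ and $\bar d$ at will. By Lemma 4.6(3), $\bar d$ remains independent over $Ca$.

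It suffices to meet a given dense family $\mathcal P$ for $\bar d$ over $Ca$. Let $C_1\supseteq C$ be any finite set over which $e\bar d$ is independent. Choose $a^+\supseteq C_1a$ in $\mathcal P$, with $\bar d$ independent over $a^+$. Choose $C^+\supseteq C_1$ over which $a^+$ is a cell with basis $e$. Move $C^+$ over $a^+$ so that $\bar d$ is independent over $C^+a^+$.

Thus the sets $C^+$ admitting such an $a^+$, for some realization of $\operatorname{tp}(a/Ce\bar d)$, form a dense family for $e\bar d$ over $C$. One of them is included in $M$, and it gives the required extension. In the limit, $M$ and the tuples $a$ form $M'$. ∎

**Main Theorem 7.4** (ZFC). If the class of atomic models of a countable complete theory is not $\omega$-stable, then it has $2^{\aleph_1}$ nonisomorphic models of size $\aleph_1$.

*Proof.* Otherwise the assumption of Section 4 holds. For each limit $\beta<\omega_1$, fix a ladder $C_\beta$ consisting of successor ordinals. Arrange that every finite set of successor ordinals is an initial segment of some $C_\beta$.

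We build a continuous chain of countable models $N_\alpha$, with systems
$$J_\alpha=\{d_s:s\text{ is a finite set of successor ordinals below }\alpha\}.$$
Start with a system $\{d_\emptyset\}$ over $N_0=N_1$. For successor $\alpha$, apply Lemma 7.2 to obtain $N_{\alpha+1}$, and call the new copy of $d_s$ by the name $d_{s\cup\{\alpha\}}$.

For limit $\beta$, write $C_\beta=\{\gamma_0<\gamma_1<\cdots\}$ and $s_n=\{\gamma_i:i<n\}$. By Lemma 7.2, the types
$$\operatorname{tp}(d_{s_n}/N_{\gamma_n}J_{\gamma_{n-1}})\qquad(n\ge1)$$
increase. Let $e_\beta$ realize their union. Then $J_\beta\cup\{e_\beta\}$ is a system over $N_\beta$, since each requirement is already met over some $N_{\gamma_n}$. Use Lemma 7.3 to put $e_\beta$ into $N_{\beta+1}$.

Let $N=\bigcup_\alpha N_\alpha$. Following [BLS24], a *limit type* is a type over $N$ whose restriction to each countable set is realized in $N$. We consider those in the variables of $D$. For $\gamma<\beta$ we have
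$$e_\beta\equiv_{N_\gamma}d_{C_\beta\cap\gamma}.\tag{1}$$
By the choice of ladders, each $\operatorname{tp}(d_s/N)$ is therefore a limit type. Moreover, $e_\beta$ differs over $N_\beta$ from every member of $J_\beta$. Hence
$$e_\beta\not\equiv_{N_\beta}e_{\beta'}\qquad(\beta<\beta').\tag{2}$$

Collapse a countable elementary submodel containing this construction. Apply Fact 2.4 over it to the tree of types over the $N_\gamma$ that are realized in $N$. Let $\mathfrak M_0$ be the generic extension. In $\mathfrak M_0$, enumerate the limit types as $\langle q_\xi:\xi<\omega_1\rangle$. By (2) and Fodor's lemma, the following set contains a club:
$$Z=\{\beta\text{ limit}:e_\beta\text{ realizes no }q_\xi\restriction N_\beta\text{ with }\xi<\beta\}.$$
Form $N^S$ by making $\delta$ principal with $Z_\delta=Z$ for $\delta\in S$, and a gap otherwise.

The actual limit types of $N^S$ are exactly the $q_\xi$, $\xi\in I$. Indeed, an actual limit type determines a cofinal branch of the internal tree. The map $h$ of Fact 2.4 takes some value cofinally often on that branch, say at $t$. The internal chain $\{t'\ge t:h(t')=h(t)\}$ then determines the type.

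Suppose $f:N^S\cong N^{S'}$, with $S\setminus S'$ stationary. Use primes for objects on the $S'$ side. For $\delta$ in a club $\mathcal C$, the map $f$ takes $N^S_\delta$ onto $N^{S'}_\delta$, and $\{q_\xi:\xi\in I_\delta\}$ onto $\{q'_\xi:\xi\in I'_\delta\}$. Choose a limit point $\delta$ of $\mathcal C$ in $S\setminus S'$. Let $\beta=\min(I\setminus I_\delta)$ and $d=f(e_\beta)$.

Let $g(\xi)$ be the least $\gamma$ such that $d$ does not realize $q'_\xi\restriction N'_\gamma$, or $0$ if there is none. This function is internal on the $S'$ side. Since $\beta\in Z$, such a $\gamma$ exists in $I'_\delta$ for every $\xi\in I'_\delta$.

By Proposition 3.1(3), $g$ is dominated on $I'_\delta$ by a function in $\mathfrak M'_\delta$. This function belongs to $\mathfrak M'_\epsilon$ for some $\epsilon\in\mathcal C\cap\delta$. Thus $d$ realizes no $q'_\xi\restriction N^{S'}_\epsilon$ with $\xi\in I'_\epsilon$.

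On the other hand, $s=C_\beta\cap I_\epsilon$ is finite, so the limit type of $d_s$ has an index in $I_\epsilon$. By (1), $e_\beta$ realizes its restriction to $N^S_\epsilon$. This contradicts $\epsilon\in\mathcal C$. Hence there are $2^{\aleph_1}$ models. ∎

## 8. Applications

**Fact 8.1** (Shelah [Sh75, Sh83]; see [Bal09, Chapters 6 and 19]). The following hold in ZFC.

1. The models of a complete sentence of $L_{\omega_1,\omega}$ are, after a definitional expansion, the atomic models of a countable complete theory.
2. A sentence $\varphi$ of $L_{\omega_1,\omega}$ with $1\le I(\aleph_1,\varphi)<2^{\aleph_1}$ is implied by a complete sentence with an uncountable model.
3. An $\omega$-stable atomic class has amalgamation and is Galois-stable in $\aleph_0$. If it has an uncountable model, then it has one of size $\aleph_2$.

**Corollary 8.2.** Let $\varphi$ be a sentence of $L_{\omega_1,\omega}$ with $1\le I(\aleph_1,\varphi)<2^{\aleph_1}$. Then $\varphi$ has a model of size $\aleph_2$. If $\varphi$ is complete, it is $\omega$-stable, and its countable models have amalgamation for $L_{\omega_1,\omega}$-elementary embeddings.

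*Proof.* Apply Main Theorem 7.4 to the atomic class given by Fact 8.1(1),(2), and use Fact 8.1(3). ∎

An AEC has *finite character* [Kue08] if $M\le_{\mathbf K}N$ holds whenever $M\subseteq N$ are in $K$ and each finite subset of $M$ is fixed by some $\mathbf K$-embedding of $M$ into $N$. For such classes, the next corollary removes the cardinal arithmetic from [Leu21, Fact 3.13] at $\lambda=\aleph_0$.

**Corollary 8.3.** Let $\mathbf K$ be an AEC with finite character and $\operatorname{LS}(\mathbf K)=\aleph_0$. If $I(\aleph_0,\mathbf K)=1$ and $I(\aleph_1,\mathbf K)<2^{\aleph_1}$, then $\mathbf K$ has amalgamation and is stable in $\aleph_0$. If also $K_{\aleph_1}\ne\emptyset$, then $K_{\aleph_2}\neq\emptyset$.

*Proof.* We check that $\le_{\mathbf K}$ is $L_{\omega_1,\omega}$-elementary substructure on countable models. Given such a substructure, each finite tuple is fixed by an isomorphism onto the larger model. So finite character gives one direction.

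For the other we recall a standard argument of Shelah. Otherwise, take a formula of least complexity which is not absolute between countable models related by $\le_{\mathbf K}$. We may take it to be $\exists y\,\psi(x,y)$, with $\psi$ absolute. For some $M\le_{\mathbf K}N$ and $a\in M$, it holds of $a$ in $N$ but not in $M$.

By categoricity, build a continuous $\omega_1$-chain with $(M_{\alpha+1},M_\alpha,a_\alpha)\cong(N,M,a)$. By Fodor's lemma, $a_\alpha=a_\beta$ for some $\alpha<\beta$. The formula holds in $M_{\alpha+1}$ and fails in $M_\beta$, contradicting the absoluteness of $\psi$.

An AEC with Löwenheim–Skolem number $\aleph_0$ is determined on infinite models by its countable part. So $\mathbf K_{\ge\aleph_0}$ is the class of models of a complete sentence. Apply Main Theorem 7.4 and Fact 8.1. ∎

**Remark 8.4.** By Shelah's example [Sh87, §6], finite character cannot be omitted from Corollary 8.3 in ZFC.

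**Question 8.5.** Suppose an atomic class has fewer than $2^{\aleph_n}$ models of size $\aleph_n$ for every $n\ge1$. Is it provable in ZFC that the class is excellent?
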